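\documentclass[10pt]{article}
\usepackage{amsmath, amsthm, amssymb}

\title{O'Grady's manifolds, Lefschetz operators and the dual polar space of $\mathrm{Sp}_6(\mathbb F_2)$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\F}{\mathbb F}
\newcommand{\PP}{\mathbb P}
\newcommand{\VV}{\mathbb V}
\newcommand{\TT}{\mathbb T}
\newcommand{\pts}{\mathcal P}
\newcommand{\vecs}{\mathcal E}
\newcommand{\g}{\mathfrak g}
\newcommand{\so}{\mathfrak{so}}
\newcommand{\bq}{\mathbf q}
\newcommand{\bv}{\mathbf v}
\newcommand{\sX}{\mathsf X}
\newcommand{\sZ}{\mathsf Z}
\newcommand{\sA}{\mathsf A}
\newcommand{\sB}{\mathsf B}
\newcommand{\tH}{\widetilde H}
\newcommand{\iso}{\cong}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Pf}{Pf}
\DeclareMathOperator{\Sp}{Sp}

\newtheorem{theorem}{Theorem}[subsection]
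\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{subsection}

\begin{document}
\maketitle

\begin{abstract}
We compute the cup product on the rational cohomology of O'Grady's two
hyperk\"ahler manifolds. For Hilbert schemes of K3 surfaces and for
generalized Kummer varieties the product was found in \cite{LS1,Br,NW}. So the
rational cohomology ring is now determined for every known compact
hyperk\"ahler manifold.

For O'Grady's examples the cohomology was known as a module for the Lie algebra
generated by the Lefschetz operators \cite{GKLR}. This does not give the ring.
In dimension six it leaves open a cubic form on a $135$-dimensional space of
Hodge classes.

We compute this form on the double cover of \cite{MRS}. There is a basis,
canonical up to sign, indexed by the Lagrangian subspaces of $\F_2^6$, in
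which the form is a sum of $315$ monomials, one for each isotropic plane. In
dimension ten we give a presentation by generators and relations.
\end{abstract}

\section{Introduction}

The subject of this paper is the cup product on the rational cohomology of
O'Grady's hyperk\"ahler manifolds of dimensions six and ten. Multiplication by
any class is an operator commuting with the Lefschetz operators, and we use
this to cut the problem down to a short list of structure constants. We then
evaluate the constants on one model of each manifold. In dimension six the
answer is governed by a finite geometry.

We start with what was known.

\medskip
Let $X$ be a compact hyperk\"ahler (irreducible holomorphic symplectic)
manifold. The known examples are deformations of Hilbert schemes of points on
K3 surfaces, of generalized Kummer varieties, and of two manifolds found by
O'Grady \cite{OG1,OG2}. The last two deformation types are called OG10 and OG6.

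For the Hilbert schemes the ring $H^*(X,\Q)$ was computed by Lehn and Sorger
\cite{LS1}, and for the Kummer varieties by Britze and Nieper-Wi{\ss}kirchen
\cite{Br,NW}. These varieties resolve quotients by a symmetric group, and the
answer is an orbifold cohomology ring. O'Grady's manifolds resolve
singularities which are not quotient singularities, and that description is
not available.

\medskip
The additive structure has been worked out in stages. Rapagnetta
\cite{Ra1,Ra2} found the quadratic form on $H^2$ and the Fujiki constant. By
Verbitsky's theorem \cite{Ve}, these determine the subring generated by $H^2$.
The Hodge numbers are due to Mongardi, Rapagnetta and Sacc\`a \cite{MRS} for
OG6, and to de Cataldo, Rapagnetta and Sacc\`a \cite{dCRS} for OG10. Green,
Kim, Laza and Robles \cite{GKLR} then decomposed the cohomology under the
Looijenga--Lunts--Verbitsky algebra, and Floccari \cite{Fl1} gave an additive
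formula for the motive of the six-dimensional resolutions.

The result of \cite{GKLR} is the closest to ours. It tells us how to multiply
by a class of degree two. It does not give the product of two classes lying
outside the subring generated by $H^2$, and for OG6 that subring accounts for
only $210$ of the $1920$ dimensions. Intersection numbers of such classes play
a part in work on the Hodge conjecture for Kummer type \cite{Fl2,FF}. To our
knowledge they had not been determined for O'Grady's examples.

\bigskip
To state the answer, put $H=H^2(X,\Q)$, with Beauville--Bogomolov form
$q(z)=(z,z)$. By Poincar\'e duality, a polynomial in a set of generators
vanishes in $H^*(X,\Q)$ exactly when its product with every monomial has
integral zero. So generators and their intersection numbers specify the ring.

Let $\pts$ be the set of Lagrangian subspaces of a six-dimensional symplectic
space over $\F_2$. An isotropic plane lies in three of them, and such a triple
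is called a {\it line}. There are $135$ points and $315$ lines. This is the
{\it dual polar space} of $\Sp_6(\F_2)$.

\begin{theorem}\label{main6}
Let $X$ be of type OG6. There are a linear map $\omega:\wedge^2H\to H^4(X,\Q)$,
classes $u_p\in H^4(X,\Q)$ for $p\in\pts$, and classes
$\zeta_1,\dots,\zeta_{240}\in H^6(X,\Q)$, which together with $H$ generate
$H^*(X,\Q)$. For $z\in H$ and $a,b\in\wedge^2H$ they satisfy
\begin{gather*}
\int z^6=60\,q(z)^3,\qquad
\int z^2\omega(a)\omega(b)=q(z)(a,b)-2(\iota_za,\iota_zb),\qquad
\int\zeta_k^2=-1,\\
\int z^2u_p^2=2q(z),\qquad
\int u_pu_{p'}u_{p''}=2\quad\text{if $\{p,p',p''\}$ is a line.}
\end{gather*}
Apart from these and their polarizations in $z$, every product of generators
has integral zero.
\end{theorem}

The ring remembers the geometry: each of its graded automorphisms permutes the
$135$ subspaces $\Q u_p$ (corollary \ref{aut}).

For the tenfold, let $\Sym^2_0H$ be the span of the squares of isotropic
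vectors, and let $\bq\in\Sym^2H$ be the tensor dual to $q$.

\begin{theorem}\label{main10}
Let $X$ be of type OG10. Then $H^*(X,\Q)$ is generated by $H$ and a copy of
$\Sym^2_0H$ in degree six. Write $w(x)$ for the generator corresponding to
$x^2$. The ideal of relations is generated by
\begin{gather*}
x^6=0,\qquad x\,w(x)=0,\\
w(x)w(y)=-\frac{x^2y^2\,\bq}{96}+\frac{(x,y)\,xy\,\bq^2}{480}
-\frac{(x,y)^2\,\bq^3}{13440},
\end{gather*}
where $x$ and $y$ run over the isotropic vectors of $H$.
\end{theorem}

Section \ref{sec_llv} extracts what the Lefschetz operators alone can give.
For OG10 one rational number is left over. For OG6 there are several unknowns,
the main one being a cubic form in $135$ variables. Section \ref{sec_polar} is
pure algebra; it realizes the dual polar space by $16\times16$ matrices.

In section \ref{sec_res} we recall the geometry we need. In section
\ref{sec_div} we produce the classes $w$ and $\omega$ from the exceptional
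divisor of O'Grady's resolution. The cubic form is computed in section
\ref{sec_cubic}, on the double cover of \cite{MRS}. That cover is of
$K3^{[3]}$ type and contains $256$ projective spaces, whose classes we
determine. The cubic form comes out as a global term plus $256$ local terms.
The global term involves $1575$ monomials, and the local terms cancel all but
$315$ of them. Section \ref{sec_rings} finishes the proofs.

\subsection{Notation.}

Cohomology has rational coefficients unless we say otherwise. Exterior powers
of a quadratic space carry the form given by Gram determinants, and
$\iota_z(x\wedge y)=(z,x)y-(z,y)x$. We write $\langle a_1,\dots,a_k\rangle$
for a diagonal quadratic form.

The Fujiki relation is $\int z^{2n}=c_X\,q(z)^n$, where $2n=\dim X$. The
constant $c_X$ is $3$, $15$, $60$, $945$ for the types $K3^{[2]}$, $K3^{[3]}$,
OG6, OG10 respectively \cite{Ra1,Ra2}. In polarized form, $\int z_1\cdots z_{2n}$
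is $c_X/(2n-1)!!$ times the sum, over perfect matchings of $\{1,\dots,2n\}$,
of the products of the $(z_i,z_j)$. The factor $c_X/(2n-1)!!$ is $4$ for OG6
and $1$ in the other three cases.

For OG10 we have $\dim H=24$. For OG6 the lattice $H^2(X,\Z)$ is the sum of
three hyperbolic planes and $\langle-2,-2\rangle$.

\section{Lefschetz operators}\label{sec_llv}

In this section we find generators for both rings, and list the intersection
numbers which symmetry does not determine.

\subsection{The Looijenga--Lunts--Verbitsky algebra}

For $z\in H$ let $L_z$ be multiplication by $z$. Let $\g$ be the Lie algebra
generated by the $L_z$ and their duals in Lefschetz $\mathfrak{sl}_2$-triples.
Put $\tH=\Q\alpha\oplus H\oplus\Q\beta$, where $\alpha,\beta$ are isotropic
and orthogonal to $H$, and $(\alpha,\beta)=-1$.

We use the following results of \cite{LL,Ve}; see \cite[\S2]{GKLR} for the
statements over $\Q$. There is an isomorphism $\g\iso\so(\tH)$ under which
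$$L_z\alpha=z,\qquad L_zy=(z,y)\beta\quad(y\in H),\qquad L_z\beta=0.$$
The subalgebra $\so(H)$ acts on $H^*(X)$ by derivations of degree zero,
extending its standard action on $H$. Its real points contain the operator
which is $i(r-s)$ on $H^{r,s}$, so $\so(H)$-equivariant maps are morphisms of
Hodge structures, up to Tate twist. The Poincar\'e pairing, multiplied by
$(-1)^k$ on $H^{2k}$, is $\g$-invariant.

Write $V_\lambda$ for the irreducible $\g$-module of highest weight $\lambda$.

\begin{theorem}[Green, Kim, Laza, Robles {\cite[theorem 1.2]{GKLR}}]\label{gklr}
As $\g$-modules,
\begin{align*}
H^*(X)&=V_{(5)}\oplus V_{(2,2)}&&\text{for OG10},\\
H^*(X)&=V_{(3)}\oplus\wedge^3\tH\oplus\tH^{\oplus135}\oplus\Q^{\oplus240}
&&\text{for OG6}.
\end{align*}
\end{theorem}

The irreducible modules occurring here are absolutely irreducible, self-dual
and defined over $\Q$. So the decompositions hold over $\Q$, and distinct
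isotypic summands are orthogonal for the Poincar\'e pairing. The first summand
is the subring generated by $H$; in degree $2k\le\dim X$ it is $\Sym^kH$. By
the Poincar\'e--Birkhoff--Witt theorem, each irreducible summand is generated
over $\Sym H$ by its piece of lowest degree.

\subsection{Generators}

\begin{proposition}\label{gen10}
Let $X$ be of type OG10. There is an $\so(H)$-equivariant injection
$w:\Sym^2_0H\to H^6(X)$ such that $H^6(X)=\Sym^3H\oplus w(\Sym^2_0H)$, and
such that $H$ and the image of $w$ generate $H^*(X)$. For some
$\kappa\in\Q^\times$ and all isotropic $x,y$,
$$\int z^4w(x)w(y)=\kappa\,\big(q(z)(x,y)-2(z,x)(z,y)\big)^2 .$$
A product of generators with one or three factors $w$ has integral zero.
\end{proposition}
\begin{proof}
Realize $V_{(2,2)}$ inside $\Sym^2(\wedge^2\tH)$. Its lowest piece is spanned
by the vectors $w(x)=(\alpha\wedge x)^2$ with $x$ isotropic, and lies in
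degree six. We have
$$e^{L_z}\alpha=\alpha+z+\tfrac12q(z)\beta,\qquad e^{L_z}x=x+(z,x)\beta,$$
and so
$$\big(e^{L_z}(\alpha\wedge x),\alpha\wedge y\big)
=-\tfrac12q(z)(x,y)+(z,x)(z,y).$$
The invariant form on $V_{(2,2)}$ is unique up to a scalar, so squaring gives
the formula.

A product with one factor $w$ has integral zero by orthogonality. With three
factors, $\int z\,w(x)w(x')w(x'')$ is an $\mathrm{SO}(H_\C)$-invariant tensor
of order seven. It vanishes because $-1\in\mathrm{SO}(H_\C)$.
\end{proof}

For OG6, write the last two summands in theorem \ref{gklr} as $\tH\otimes U$
and $Z$. We identify $U$ with $\alpha\otimes U\subset H^4(X)$. The space $Z$
lies in $H^6(X)$.

\begin{proposition}\label{gen6}
Let $X$ be of type OG6. There is an $\so(H)$-equivariant injection
$\omega:\wedge^2H\to H^4(X)$ such that
$H^4(X)=\Sym^2H\oplus\omega(\wedge^2H)\oplus U$, and such that $H$,
$\omega(\wedge^2H)$, $U$ and $Z$ generate $H^*(X)$. For some
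$\kappa\in\Q^\times$ and some symmetric form $b_U$ on $U$,
$$\int z^2\omega(a)\omega(b)=\kappa\big(q(z)(a,b)-2(\iota_za,\iota_zb)\big),
\qquad \int z^2uu'=q(z)\,b_U(u,u').$$
The only other products of generators whose integral can be non-zero are those
of the shapes $z^6$, $\omega\omega u$, $uuu$ and $\zeta\zeta$, with $u\in U$
and $\zeta\in Z$.
\end{proposition}
\begin{proof}
Put $\omega(a)=\alpha\wedge a\in\wedge^3\tH$. Then
\begin{equation}\label{Lomega}
L_z\omega(a)=z\wedge a+\alpha\wedge\beta\wedge\iota_za ,
\end{equation}
and this vector has square $q(z)(a,a)-2(\iota_za,\iota_za)$ in $\wedge^3\tH$.
That gives the first formula. The second follows from $L_z^2\alpha=q(z)\beta$.

The shapes $z^4\omega$, $z^4u$, $z^2\omega u$, $z^3\zeta$, $z\omega\zeta$ and
$zu\zeta$ give zero by orthogonality. The shapes $\omega uu$ and
$\omega\omega\omega$ give zero because $\wedge^2H\iso\so(H)$ has no invariant
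polynomials of degree one or three.
\end{proof}

In both propositions we may rescale the injection, which multiplies $\kappa$
by a square.

\section{The dual polar space}\label{sec_polar}

In this section we attach a symmetric $16\times16$ matrix to each point of
$\pts$, in such a way that traces detect the lines. We then show that the
cubic form defined by the lines determines its own coordinates.

\subsection{Coordinates}

Let $\VV$ be a four-dimensional vector space over $\F_2$. The next lemma is
the classical spinor description of $\pts$, in the form we need.

\begin{lemma}\label{spinor}
We can identify $\pts$ with the set of non-zero pairs
$(c,d)\in\VV\oplus\VV^*$ such that $d(c)=0$. The lines are then the sets of
non-zero vectors in those planes whose projections to $\VV$ and $\VV^*$ have
the same dimension and annihilate each other.
\end{lemma}
\begin{proof}
As symplectic space take $\wedge^2\VV$ with the wedge pairing, which is the
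polarization of the Pfaffian $\Pf$. Identify $\VV^*$ with $\wedge^3\VV$. An
element $t\in\wedge^2\VV$ acts on $\VV\oplus\VV^*$ by
$(c,d)\mapsto(\iota_dt,\,t\wedge c)$, with square $\Pf(t)$. So the operators
$\rho(t)=t+\Pf(t)$ satisfy
$$\rho(t)^2=0,\qquad\rho(t)\rho(t')+\rho(t')\rho(t)=t\wedge t',$$
and $\rho$ is linear on isotropic subspaces.

Let $t_1,\dots,t_k$ be a basis of an isotropic subspace. Choose $t'$
orthogonal to $t_1,\dots,t_{k-1}$ but not to $t_k$. Then $\rho(t_k)$ and
$\rho(t')$ preserve the common kernel of $\rho(t_1),\dots,\rho(t_{k-1})$, and
on it the kernel of $\rho(t_k)$ equals its image. Hence the common kernel of
all the $\rho(t_i)$ has dimension $2^{3-k}$.

A Lagrangian therefore kills a unique non-zero vector. This vector determines
the Lagrangian, since elements killing the same non-zero vector are
orthogonal. An isotropic plane kills a plane, whose three non-zero vectors
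correspond to the three Lagrangians containing it.

There are two kinds of isotropic plane. If $\Pf$ vanishes on it, it is
$c\wedge\ker d$ with $d(c)=0$, and it kills $(c,0)$ and $(0,d)$. Otherwise it
has a basis $t_1,t_2$, where $t_1$ spans $\wedge^2C$ for a plane $C\subset\VV$
and $\Pf(t_2)=1$. Then $\ker\rho(t_1)=C\oplus C^\perp$, and $t_2$ acts on this
as an involution exchanging the summands. So the common kernel is the graph of
an isomorphism $C\to C^\perp$.

In both cases the kernel is a plane as in the statement. There are
$105+35\cdot6=315$ such planes, and $135$ non-zero pairs with $d(c)=0$, so all
of them occur.
\end{proof}

\subsection{Matrices}\label{sub_mat}

Fix a non-degenerate quadratic form $Q$ on $\VV$ of Arf invariant zero, and
use its polarization $c\cdot d$ to identify $\VV^*$ with $\VV$. The set
$\TT=\{Q=1\}$ has six elements. A non-constant affine function takes the value
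$1$ on two or four of them. The supports of the functions $Q+(\text{affine})$
are the $16$ translates of $\TT$ and their complements.

Let $\vecs\subset\Q^\VV$ be the set of vectors which are $\pm1$ on a translate
of $\TT$ and zero elsewhere, with an even number of minus signs. It has $512$
elements. For a symmetric matrix $u$ and $\eta\in\vecs$ put
$$u[\eta]=\tfrac12\,\eta^tu\,\eta .$$

Let $\sX_c$ be translation by $c$ on $\Q^\VV$, and let $\sZ_d$ be the
conjugate of $\sX_d$ by the diagonal matrix $(-1)^Q$. Then
$\sX_c\sZ_d=(-1)^{c\cdot d}\sZ_d\sX_c$. The matrices $\pm\sX_c\sZ_d$ form the
usual extraspecial group of order $512$. They are the products of translations
with diagonal matrices $(-1)^{\text{affine}}$, and all but $\pm1$ have trace
zero. For $p=(c,d)\in\pts$ define
$$\Pi_p=\sX_c\sZ_d\quad\text{if $c=0$ or $d=0$},\qquad
\Pi_p=-\sX_c\sZ_d\quad\text{otherwise.}$$

\begin{lemma}\label{pauli}
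i) The $\Pi_p$ are a basis of the symmetric matrices of trace zero, and
$\tr(\Pi_p\Pi_{p'})=16\,\delta_{pp'}$.

ii) The sum $\sum_{\eta\in\vecs/\pm}\Pi_{p_1}[\eta]\cdots\Pi_{p_k}[\eta]$ is
$256$ if $p_1+\dots+p_k=0$, and zero otherwise.

iii) $\tr(\Pi_p\Pi_{p'}\Pi_{p''})=0$ unless $p+p'+p''=0$. In that case it is
$-16$ if $\{p,p',p''\}$ is a line, and $16$ if not.
\end{lemma}
\begin{proof}
i) Each $\Pi_p$ is orthogonal and has square $1$, so it is symmetric. The
traces are clear, and $135=\binom{17}{2}-1$.

ii) Let $\varphi$ be the constant function $1$, and let $\psi=(-1)^Q$. The
indicator function of $\TT$ is $\eta_0=(\varphi-\psi)/2$. The $\sX_c$ fix
$\varphi$, the $\sZ_d$ fix $\psi$, and $\varphi^t\psi=4$. Moreover
$\varphi^t\sZ_d\varphi=16\delta_{d0}$ and $\psi^t\sX_c\psi=16\delta_{c0}$. So
for $(c,d)\in\pts$,
$$\eta_0^t\,\sX_c\sZ_d\,\eta_0=\tfrac14(16\delta_{d0}+16\delta_{c0}-8).$$
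Thus $\Pi_p[\eta_0]=1$ for all $p$.

By the properties of $\TT$ recalled above, the extraspecial group acts simply
transitively on $\vecs$. If $\eta=\pm\sX_{c'}\sZ_{d'}\eta_0$, then
$\Pi_p[\eta]=(-1)^{c\cdot d'+d\cdot c'}$. Now use orthogonality of characters.

iii) Suppose $p+p'+p''=0$, with $p=(c,d)$ and $p'=(c',d')$. As $p''\in\pts$ we
have $c\cdot d'=c'\cdot d$. The product of the three matrices is the scalar
$(-1)^{m+c\cdot d'}$, where $m$ is the number of points among $p,p',p''$ with
both components non-zero.

If both projections of the plane have dimension two, then $m=3$. The scalar is
then $-1$ exactly when $c\cdot d'=0$, that is, when the projections annihilate
each other. In all other cases one of the points has a zero component, which
forces $c\cdot d'=0$. For projections of dimensions $\{2,1\}$, $\{2,0\}$,
$\{1,1\}$ we get $m=2,0,1$ respectively. Compare with lemma \ref{spinor}.
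\end{proof}

\subsection{Rigidity}

Give $\Q^\pts$ the quadratic form $|\xi|^2=\sum\xi_p^2$ and the cubic form
$\sum_{\text{lines}}\xi_p\xi_{p'}\xi_{p''}$.

We recall some facts from \cite[\S9.4]{BCN}. The automorphism group of the
dual polar space is $\Sp_6(\F_2)$. The adjacency matrix $\sA$ of the
collinearity graph has eigenvalues $14,5,-1,-7$, and
$\sA^2=14+\sA+3\sA_2$, where $\sA_2$ is the matrix of pairs at distance two.
The Lagrangians containing a given non-zero vector form a {\it quad}. Its
points can be labelled by the pairs from $\{1,\dots,6\}$, so that collinear
means disjoint. Each $4$-cycle of the graph, and each pair of concurrent
lines, lies in exactly one quad.

\begin{proposition}\label{rigid}
An automorphism of $\Q^\pts$ preserving both forms up to scalars permutes the
coordinate axes. The automorphisms preserving both forms exactly make up the
group $(\Z/2)^{15}\rtimes\Sp_6(\F_2)$.
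\end{proposition}
\begin{proof}
Let $M_\xi$ be the Hessian matrix of the cubic at $\xi$. Its $(p,p')$ entry is
$\xi_{p''}$ if $\{p,p',p''\}$ is a line, and zero if there is no such line. We
have $\tr M_\xi^2=14|\xi|^2$. So an automorphism preserving both forms up to
scalars is a multiple of one preserving them exactly. The latter preserves the
quartic
$$\Phi(\xi)=\tr M_\xi^4-2|M_\xi\xi|^2 .$$

We compute $\Phi$. Put $y_p=\xi_p^2$. Let $N$ be the sum, over unordered pairs
of concurrent lines, of the product of the coordinates at the four points
other than the intersection. Then
$$|M_\xi\xi|^2=2y^t\sA y+8N.$$
The trace of $M_\xi^4$ is a sum over closed walks of length four. Those with a
repeated vertex contribute $2|\sA y|^2-14|y|^2$. The others run round a
$4$-cycle, in one of eight ways. In a quad a $4$-cycle can be labelled
$12,45,13,46$. The third points on its sides are $36,26,25,35$, and these lie
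on two lines through $14$. Exactly one other $4$-cycle, namely $24,15,34,16$,
gives the same pair of lines. So these walks contribute $16N$, and
$$\Phi=y^t\sB y,\qquad \sB=2\sA^2-4\sA-14=14-2\sA+6\sA_2 .$$

The symmetric $4$-tensor of $3\Phi$ acts on symmetric matrices by contraction.
On diagonal matrices it acts as $28+\sB=2(\sA-1)^2+12$, with eigenvalues at
least $20$. The elementary off-diagonal symmetric matrices are eigenvectors,
with eigenvalues $2\sB_{pp'}\in\{-4,0,12\}$. So our automorphism preserves the
space of diagonal matrices, and hence permutes the axes.

It is therefore a signed permutation matrix. The permutation preserves the
lines, and the signs have product $1$ along every line. The group of such
signs is dual to the universal embedding space of the dual polar space, which
has dimension $15$ over $\F_2$ \cite{BB}.
\end{proof}

\section{O'Grady's resolutions}\label{sec_res}

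The ring $H^*(X)$ depends only on the deformation type, so we are free to
choose $X$. In this section we fix one model of each type and recall its
geometry.

\subsection{The exceptional divisor}\label{sub_exc}

For OG10, let $S$ be a very general polarized K3 surface, and let $X_0$ be the
moduli space of semistable sheaves on $S$ with Mukai vector $\bv=(2,0,-2)$.
For OG6, let $(A,\theta)$ be a very general principally polarized abelian
surface, and let $X_0$ be the Albanese fibre of the moduli space with Mukai
vector $\bv=(0,2\theta,2)$. Let $\Sigma$ be the singular locus of $X_0$, and
let $\pi:X\to X_0$ be the blow-up of $\Sigma$.

\begin{theorem}[\cite{OG1,OG2,LS2,PR,Ra1,Ra2}]\label{resol}
i) $X$ is a projective hyperk\"ahler manifold of the stated type. The
exceptional locus $E=\pi^{-1}(\Sigma)$ is an irreducible divisor. The general
fibre of $E\to\Sigma$ is a $\PP^1$ on which $E$ has degree $-2$.

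ii) The map $\pi^*$ is injective on $H^2(X_0)$. Its image is $[E]^\perp$, and
is Hodge isometric to $\bv^\perp$ in the rational Mukai lattice.

iii) For OG10, $\Sigma=(M\times M)/S_2$ with $M=S^{[2]}$, and $q(E)=-6$. For
OG6, $\Sigma=(A\times A)/{\pm1}$, and $q(E)=-8$.
\end{theorem}

In particular $H=T\oplus\Q^3$ as a Hodge structure, where $T$ is the
transcendental part of $H^2$ of the surface. The Hodge group of $T$ is
$\mathrm{SO}(T)$, and $\dim T$ is $21$ or $5$.

For $\gamma\in H^k(\Sigma)$, let $j(\gamma)\in H^{k+2}(X)$ be the image of the
product of $\pi^*\gamma\in H^k(E)$ with the class of $E$ in $H^2_E(X)$. The
map $j$ can be computed as a Gysin map from a resolution of $E$, so it is a
morphism of Hodge structures up to twist. For $z\in H^2(X_0)$ we have
\begin{equation}\label{gysin}
z\,j(\gamma)=j(z|_\Sigma\,\gamma),\qquad
\int_Xj(\gamma)j(\gamma')=\int_E\pi^*(\gamma\gamma')\,[E]=-2\int_\Sigma\gamma\gamma' .
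\end{equation}

\subsection{The double cover}\label{sub_cover}

Now let $X$ be the sixfold. Over the $256$ singular points of $\Sigma$ the
fibres of $\pi$ are quadric threefolds $G_i$. We view each as the Lagrangian
Grassmannian of a symplectic space $\C^4$, with tautological bundle
$\mathcal S$.

Let $K$ be the Kummer K3 surface of $A$. Write $C_\mu$ for its $16$ nodal
curves, and $h$ for the class of a plane section of the Kummer quartic. Let
$\mathcal M$ be the moduli space of sheaves on $K$ with Mukai vector
$\bv'=(0,h,1)$, stable for a generic polarization.

\begin{theorem}[Mongardi, Rapagnetta, Sacc\`a {\cite[\S\S1--5]{MRS}}]\label{mrs}
There is a projective hyperk\"ahler manifold $Y$ of type $K3^{[3]}$, with a
symplectic birational involution $\tau$ and $256$ disjoint subvarieties
$P_i\iso\PP^3$, such that the following hold.

i) $\tau$ is regular on the blow-up $Y'$ of $Y$ along the $P_i$. Each
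exceptional divisor $I_i$ is the variety of pairs of orthogonal lines in the
symplectic space $\C^4$. The map $I_i\to P_i$ is the first projection, and
$\tau$ exchanges the two lines.

ii) The fixed locus $\Delta\subset Y'$ is a smooth fourfold, which meets $I_i$
transversally in the diagonal. Let $W$ be the blow-up of $Y'$ along $\Delta$,
let $F$ be the exceptional divisor, and let $J_i$ be the inverse image of
$I_i$. Then $W/\tau$ is the blow-up of $X$ along the $G_i$.

iii) The resulting map $\varepsilon:W\to X$ has
$\varepsilon^{-1}(E)=F\cup\bigcup J_i$, and it identifies $J_i$ with the
bundle $\PP(\mathcal S)\times_{G_i}\PP(\mathcal S)$ over $G_i$.

iv) $Y$ is birational to $\mathcal M$, and $\tau$ corresponds to the tensor
product with $\mathcal O_K(\frac12\sum C_\mu)$.
\end{theorem}

By the blow-up formula, a class on $W$ comes from $X$ if it is
$\tau$-invariant and its restriction to each $J_i$ comes from $G_i$. We then
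say that it {\it descends}. The map $\varepsilon^*$ is injective and doubles
integrals.

\medskip
We need three more facts. The first is classical; see \cite{Ni} for the
lattice. The nodal curves can be indexed by $\mu\in\VV$ in such a way that
$\frac12(h-\sum_{\mu\in\TT}C_\mu)$ is integral (it is the class of a trope).
With this indexing, a combination $\sum x_\mu C_\mu$ is integral exactly when
the $2x_\mu$ are integers whose reductions modulo $2$ form an affine function
of $\mu$.

\begin{theorem}[Bayer, Macr\`i {\cite[lemma 11.3, theorem 12.3]{BM}}]\label{bm}
Under the Mukai isometry $H^2(\mathcal M,\Z)\iso\bv'^\perp$, the support map
$\mathcal M\to|h|$ is given by the class $\pm(0,0,1)$. No algebraic integral
class of square $-2$ in $\bv'^\perp$ is orthogonal to an interior point of the
movable cone.
\end{theorem}

\begin{theorem}[Harvey, Hassett, Tschinkel {\cite[theorem 1.1, \S7]{HHT}}]\label{hht}
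Let $P\iso\PP^3$ lie in a manifold of type $K3^{[3]}$. Let $\ell$ be the class
of a line in $P$, regarded as an element of $H^2$ by means of the
Beauville--Bogomolov form. Then $(\ell,\ell)=-3$ and
$[P]=\ell^3/6+\ell c_2/24$.
\end{theorem}

\section{Classes on the exceptional divisor}\label{sec_div}

In this section we compute the constants $\kappa$ of propositions \ref{gen10}
and \ref{gen6}. In each case a Hodge structure occurring with multiplicity one
lets us recognize a class $j(\gamma)$ as one of the generators.

\subsection{The tenfold}

\begin{proposition}\label{kappa10}
In proposition \ref{gen10} we can take $\kappa=-2$.
\end{proposition}
\begin{proof}
A class $z\in H^2(X_0)$ pulls back to $z_1+z_2$ on $M\times M$, where $z_1$
and $z_2$ are the two pullbacks of a class $z'\in H^2(M)$. By the Fujiki
relations and \eqref{gysin},
$$-630\,q(z)^4=\int_X[E]^2z^8=-\int_{M\times M}(z_1+z_2)^8=-630\,q_M(z')^4 .$$
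So $q_M(z')=\pm q(z)$ identically. Taking $z$ ample shows that the sign is $+$.

For isotropic $x\in T_\C$ put $\gamma(x)=x_1^2-x_1x_2+x_2^2$. Then
$x^2\mapsto j(\gamma(x))$ defines a morphism of rational Hodge structures, up
to twist,
$$\Sym^2_0T\to H^6(X)=\Sym^3H\oplus w(\Sym^2_0H).$$
Let $\sigma$ be the symplectic form. We have
$\sigma\,j(\gamma(\sigma))=j(\sigma_1^3+\sigma_2^3)=0$. Multiplication by
$\sigma$ respects the decomposition of theorem \ref{gklr}, and is injective on
$\Sym^3H$. So the first component of $j(\gamma(\sigma))$ is zero. The Hodge
structure $\Sym^2_0T$ is absolutely irreducible, and occurs once in
$\Sym^2_0H$. Hence $j(\gamma(x))=\lambda w(x)$ for some $\lambda\in\Q$.

Let $z$ be ample on $X_0$, so that $z\perp T$. Let $x,y\in T_\C$ be isotropic.
In $\gamma(x)\gamma(y)(z_1+z_2)^4$ the only terms with non-zero integral are
$x_1^2y_1^2z_2^4$, $x_2^2y_2^2z_1^4$ and $6\,x_1y_1z_1^2\,x_2y_2z_2^2$. Each
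contributes $6(x,y)^2q(z)^2$. So \eqref{gysin} gives $\kappa\lambda^2=-18$.
Replace $w$ by $\lambda w/3$.
\end{proof}

\subsection{The sixfold}

\begin{proposition}\label{kappa6}
In proposition \ref{gen6} we can take $\kappa=1$. Moreover
$\omega(\wedge^2T)\subseteq j(H^2(\Sigma))$.
\end{proposition}
\begin{proof}
Use $\theta$ to identify $H^2(A)$ with the self-adjoint endomorphisms of
$H_1(A)$. Here $T=\theta^\perp$. For $x\in T$ the Pfaffian of $t\theta-x$ is
$t^2+q(x)/2$, so the corresponding endomorphism satisfies
$\hat x^2=-q(x)/2$. If $x\perp y$, then $\hat x\hat y=-\hat y\hat x$ is
skew-adjoint, with square $-q(x)q(y)/4$.

In the same way, $H^2(\Sigma)=H^2(A\times A)$ is the space of self-adjoint
endomorphisms $\phi$ of $\Q^2\otimes H_1(A)$, and
$\big(\int\phi^4/24\big)^2=\det\phi$. Put
$$\gamma(x\wedge y)=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\otimes\tfrac12[\hat x,\hat y].$$
Then $j\circ\gamma:\wedge^2T\to H^4(X)$ is a morphism of Hodge structures. Its
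source is absolutely irreducible, and by proposition \ref{gen6} it occurs once
in $H^4(X)$. So $j\circ\gamma=\lambda\omega$ on $\wedge^2T$, for some
$\lambda\in\Q$.

Let $z$ be ample on $X_0$. As $A$ is very general, $z$ pulls back to
$m\otimes1$, with $m$ a positive definite symmetric matrix. We have
$$-96\,q(z)^2=\int_X[E]^2z^4=-\int_{A\times A}z^4=-24(\det m)^2,$$
so $\det m=2q(z)$. Let $x\perp y$ and $\gamma=\gamma(x\wedge y)$. The four
blocks of $z+t\gamma$ commute, and taking the determinant gives
$$\int_{A\times A}(z+t\gamma)^4=24\big(2q(z)-\tfrac14t^2q(x)q(y)\big)^2 .$$
Hence $\int_{A\times A}z^2\gamma^2=-4q(z)q(x)q(y)$. By \eqref{gysin},
$\kappa\lambda^2=4$. Replace $\omega$ by $\lambda\omega/2$.
\end{proof}

\section{The cubic form}\label{sec_cubic}

In this section $X$ is the sixfold, and the notation is that of section
\ref{sub_cover}. We construct $U$ out of products of two anti-invariant
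divisor classes on $Y$, and compute its intersection numbers.

\subsection{Classes of degree two}

Let $t,t'$ be the two hyperplane classes on $I_i\subset\PP^3\times\PP^3$. Put
$s=t+t'$ and $\delta=t-t'$. Then $s$ is the class of $I_i$ in
$\PP^3\times\PP^3$, and $-s$ is the class of its normal bundle in $Y'$. Let
$g$ be the hyperplane class of $G_i$. We use the same letters for the
pullbacks to $J_i$.

\begin{lemma}\label{local}
On $J_i$ we have $[J_i]=-s$, $[F]=s-g$, $\delta^2+s^2=2gs-2g^2$, and
$$\int_{J_i}(2g-s)(\delta^4-2g^2\delta^2)=12 .$$
\end{lemma}
\begin{proof}
The first formula holds because $J_i$ is the pullback of $I_i$. The divisor
$F\cap J_i$ is the locus where the two lines in $\mathcal S$ coincide, and this
gives the second.

We have $c(\mathcal S)=1-g+g^2/2$, $g^4=0$ and $\int_{G_i}g^3=2$. So
$t^2=gt-g^2/2$, and likewise for $t'$. This gives the third formula.

Put $r=t-g/2$ and $r'=t'-g/2$. Then $r^2=r'^2=-g^2/4$ and $\int g^3rr'=2$.
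Hence $\delta^2=-g^2/2-2rr'$, and $\delta^4-2g^2\delta^2=6g^2rr'$. This class
is killed by $r$ and by $r'$, while $2g-s=g-r-r'$.
\end{proof}

The involution $\tau$ acts on $H^2(Y,\Z)$ by a Hodge isometry. Let $H^+$ and
$H^-$ be its rational eigenspaces, and let $\ell_i$ be the class of a line in
$P_i$. For $y\in H^-$ put
$$\tilde y=y+\tfrac12\sum_i(y,\ell_i)[I_i]\in H^2(Y').$$

\begin{lemma}\label{deg2}
i) Each $\ell_i$ lies in $H^-$. For $y\in H^-$ the class $\tilde y$ is
anti-invariant. It restricts to zero on $\Delta$, and to
$\frac12(y,\ell_i)\delta$ on $I_i$.

ii) The classes in $H^+$ descend to $X$, and $[F]+\sum[J_i]$ descends to a
class $e$. We have $H=H^+\oplus\Q e$, an orthogonal sum, and $q_Y=2q$ on
$H^+$. The dimension of $H^-$ is $16$.

iii) For $y_1,\dots,y_6\in H^-$,
$$\int_{Y'}\tilde y_1\cdots\tilde y_6=\int_Yy_1\cdots y_6
+\frac5{16}\sum_i(y_1,\ell_i)\cdots(y_6,\ell_i).$$
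\end{lemma}
\begin{proof}
i) Let $y\in H^\pm$. On $Y'$ we have $\tau^*y=\pm y+\sum m_i[I_i]$ for some
$m_i$. Restricting to $I_i$ gives $(y,\ell_i)t'=\pm(y,\ell_i)t-m_is$. For the
upper sign this forces $m_i=(y,\ell_i)=0$. For the lower sign it gives
$m_i=-(y,\ell_i)$, which says $\tau^*\tilde y=-\tilde y$. An anti-invariant
class vanishes on the fixed locus. Finally $t-s/2=\delta/2$.

ii) We have just seen that the classes in $H^+$ are invariant on $W$ and
vanish on the $J_i$. The class $[F]+\sum[J_i]$ restricts to $-g$. So all of
these descend. Together with the $[J_i]$ they span $H^2(W)^\tau$, so
$H=H^+\oplus\Q e$. Thus $\dim H^+=7$ and $\dim H^-=23-7$.

For $x\in H^+$ the Fujiki relations give $15\,q_Y(x)^3=2\cdot60\,q(x)^3$, so
$q_Y=2q$. As $\dim\Delta=4$ we have $\int ex^5=0$, so $e\perp H^+$.

iii) By polarization we may take all the $y_k$ equal to $y$. Write
$\tilde y^6-y^6=(\tilde y-y)\sum_k\tilde y^ky^{5-k}$. Since $s/2=t-\delta/2$,
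the contribution of $I_i$ is $(y,\ell_i)^6$ times
$$\frac12\int_{I_i}\sum_k(\delta/2)^kt^{5-k}
=\int_{\PP^3\times\PP^3}\big(t^6-(\delta/2)^6\big)=\frac{20}{64}.\qedhere$$
\end{proof}

\subsection{The projective spaces}

\begin{proposition}\label{lines}
There is an orthogonal basis $(e_\mu)_{\mu\in\VV}$ of $H^-$, with
$q_Y(e_\mu)=-2$, such that the $512$ classes $\pm\ell_i$ are exactly the
vectors $\frac12\sum\eta_\mu e_\mu$ with $\eta\in\vecs$.
\end{proposition}
\begin{proof}
Identify $H^2(Y,\Z)$ with $\bv'^\perp$, by theorem \ref{mrs}(iv). The
involution commutes with the support map, so it fixes $f=(0,0,1)$. It is
symplectic, so $H^-$ consists of algebraic classes orthogonal to $f$. The
space of all such classes has as a basis $f$ and the $(0,C_\mu,0)$. Since
$\dim H^-=16$ and $f\notin H^-$, the space $H^-$ has a basis
$$(0,C_\mu,\phi_\mu),\qquad\phi_\mu\in\Q .$$

The class $\tau^*(0,C_\mu,0)=(0,-C_\mu,-2\phi_\mu)$ is integral, so
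$2\phi_\mu\in\Z$. The sum of an ample class and its image under $\tau^*$ is an
interior point of the movable cone, and is orthogonal to $H^-$. So theorem
\ref{bm} shows that $\phi_\mu\notin\Z$. We may therefore define
$e_\mu=\pm(0,C_\mu,\phi_\mu)$, with the sign chosen so that the last
coordinate lies in $\frac12+2\Z$.

Let $\ell=\pm\ell_i$. It lies in the dual lattice of $\bv'^\perp$. The Mukai
lattice is unimodular and $\bv'^2=4$, so
$\ell=\mathbf s-\frac14(\mathbf s,\bv')\bv'$ for an integral vector
$\mathbf s$. By theorem \ref{hht}, $(\mathbf s,\bv')^2=4(\mathbf s^2+3)$. As
$\mathbf s^2$ is even, $(\mathbf s,\bv')\equiv2\pmod4$. After adding a
multiple of $\bv'$ to $\mathbf s$, we get
$$\ell+\tfrac12\bv'\ \text{ is integral.}$$

Write $\ell=\frac12\sum\eta_\mu e_\mu$. Then $\sum\eta_\mu^2=6$. The middle
component of $\ell+\frac12\bv'$ is $\frac12(h+\sum\pm\eta_\mu C_\mu)$. On
subtracting the class of a trope, we see that the $\eta_\mu$ are integers, and
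that modulo $2$ they form a function $Q+(\text{affine})$. Its support has six
or ten elements. So it is a translate of $\TT$, and $\eta$ is $\pm1$ there and
zero elsewhere.

The last component of $\ell+\frac12\bv'$ is congruent to
$\frac14\sum\eta_\mu+\frac12$ modulo $\Z$. So the number of minus signs is
even, and $\eta\in\vecs$.

It remains to see that the $512$ classes are distinct. Suppose
$\ell_i=\pm\ell_k$ with $i\ne k$. Then $[P_i]=\pm[P_k]$ by theorem \ref{hht}.
But $[P_i][P_k]=0$, whereas $\int[P_i]^2=\int c_3(\Omega_{\PP^3})=-4$.
\end{proof}

\subsection{Classes of degree four}

Let $u=(u_{\mu\nu})$ be a symmetric rational matrix of trace zero. Let
$\eta_i\in\vecs$ correspond to $\ell_i$, and abbreviate $u[\eta_i]$ to $u[i]$.
Put
$$u_Y=\tfrac12\sum u_{\mu\nu}e_\mu e_\nu\in H^4(Y),\qquad
\tilde u=\tfrac12\sum u_{\mu\nu}\tilde e_\mu\tilde e_\nu\in H^4(W).$$
We have $(e_\mu,\ell_i)=-(\eta_i)_\mu$. So by lemma \ref{deg2}(i), $\tilde u$
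is invariant, vanishes on $F$, and restricts to $\frac14u[i]\delta^2$ on $J_i$.

The class $\tilde u$ need not descend, and we correct it. Let
$k_i:J_i\to W$ be the inclusion, and put
\begin{equation}\label{corr}
u_W=\tilde u+\frac14\sum_iu[i]\;k_{i*}(2g-s).
\end{equation}
This is invariant. By lemma \ref{local}, its restriction to $J_i$ is
\begin{equation}\label{restr}
\tfrac14u[i]\big(\delta^2-s(2g-s)\big)=\tfrac14u[i]\cdot(-2g^2).
\end{equation}
So $u_W$ descends to a class $\hat u\in H^4(X)$.

\begin{proposition}\label{inU}
We have $\hat u\in U$, and $\hat u\,j(\gamma)=0$ for all $\gamma\in H^2(\Sigma)$.
\end{proposition}
\begin{proof}
The restriction of $u_W$ to $F$ is pushed forward from the divisors
$F\cap J_i$. So $u_W$ annihilates the pushforward to $W$ of any class in
$H^2(F)$ which vanishes on all the $F\cap J_i$.

The class $\varepsilon^*j(\gamma)$ is of this form, by theorem \ref{mrs}(iii),
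because $J_i$ maps to a point of $\Sigma$. So is $\varepsilon^*(xe)$ for
$x\in H^+$, because $x$ vanishes on $J_i$. Hence
$$\hat u\,j(\gamma)=0,\qquad xe\,\hat u=0 .$$

Next we show that $\int z^4\hat u=0$ for all $z\in H$. By the last equation it
is enough to treat $z=x\in H^+$ and $z=e$. In the first case the integral is
$\frac12\int_Yx^4u_Y$. This is a multiple of $\tr u$, so it is zero. In the
second case note that $\tilde u$ vanishes on $F$, and that $e$ restricts to
$-g$ on $J_i$. So the integral is a multiple of $\sum_iu[i]$, which is zero by
lemma \ref{pauli}(i) and (ii).

Thus $\hat u$ has no component in $\Sym^2H$. Let $\omega(a)$ be its component
in $\omega(\wedge^2H)$. Then $xe\,\omega(a)=0$ for $x\in H^+$. Polarizing the
formula of proposition \ref{gen6}, we get
$$e\wedge\iota_xa+x\wedge\iota_ea=0\qquad\text{for all }x\in H^+ .$$
The first term lies in $e\wedge H^+$ and the second in $\wedge^2H^+$, so both
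vanish. From the second, $\iota_ea=0$, that is, $a\in\wedge^2H^+$. From the
first it follows that $a=0$.
\end{proof}

\begin{proposition}\label{products}
For symmetric matrices $u,u'$ of trace zero,
$$b_U(\hat u,\hat u')=2\tr(uu'),\qquad
\int_X\hat u^3=-4\tr(u^3)+\frac14\sum_iu[i]^3 .$$
\end{proposition}
\begin{proof}
Let $x\in H^+$. The Fujiki relation on $Y$ gives
$$\int_Yx^2u_Yu'_Y=2q_Y(x)\tr(uu'),\qquad\int_Yu_Y^3=-8\tr(u^3).$$
As $x$ vanishes on the $J_i$, the first integral equals
$2\int_Xx^2\hat u\hat u'$. Since $q_Y=2q$, this proves the first formula.

By lemma \ref{deg2}(iii),
$$\int_W\tilde u^3=-8\tr(u^3)+\frac5{16}\sum_iu[i]^3 .$$
Now write $u_W^3-\tilde u^3=(u_W-\tilde u)(u_W^2+u_W\tilde u+\tilde u^2)$. By
\eqref{corr}, \eqref{restr} and lemma \ref{local}, its integral is
$$\sum_i\frac{u[i]^3}{64}\int_{J_i}(2g-s)(4g^4-2g^2\delta^2+\delta^4)
=\frac3{16}\sum_iu[i]^3 .$$
Add the two, and divide by the degree of $\varepsilon$.
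\end{proof}

\begin{corollary}\label{basis}
The classes $u_p=\frac14\widehat{\Pi}_p$ are a basis of $U$, and
$b_U(u_p,u_{p'})=2\delta_{pp'}$. The integral $\int u_pu_{p'}u_{p''}$ is $2$
if $\{p,p',p''\}$ is a line, and zero otherwise. Moreover
$U\cdot\omega(\wedge^2H)=0$.
\end{corollary}
\begin{proof}
The formula for $b_U$ follows from lemma \ref{pauli}(i). It shows that the
$135$ classes are independent.

Polarize the cubic formula, and apply lemma \ref{pauli}(ii) and (iii). Both
terms vanish unless $p+p'+p''=0$. In that case
$\int\widehat\Pi_p\widehat\Pi_{p'}\widehat\Pi_{p''}$ is $64+64$ for a line and
$-64+64$ otherwise. Divide by $4^3$.

By propositions \ref{inU} and \ref{kappa6}, $U$ annihilates
$\omega(\wedge^2T)$. The algebra $\so(H)$ acts by derivations, kills $U$, and
acts irreducibly on $\wedge^2H$. So $U$ annihilates all of
$\omega(\wedge^2H)$.
\end{proof}

\section{The cohomology rings}\label{sec_rings}

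We now combine sections \ref{sec_llv}, \ref{sec_div} and \ref{sec_cubic}.

\subsection{Proofs of the theorems}

\begin{proof}[Proof of theorem \ref{main6}]
By propositions \ref{gen6} and \ref{kappa6} and corollary \ref{basis}, we need
only show that the intersection form on $Z$ is $\langle-1\rangle^{240}$ over
$\Q$. The classes in $Z$ are killed by $\g$, so they are primitive of type
$(3,3)$. By the Hodge--Riemann relations the form is negative definite.

Call a rational quadratic form {\it standard} if it can be diagonalized with
entries $\pm1$. The forms $\langle\pm2,\pm2\rangle$ are standard, and hence so
is $H$. The space $H^6(X)$ contains an indefinite unimodular lattice of full
rank, so it is standard too. We have an orthogonal decomposition
$$H^6(X)=\Sym^3H\ \oplus\ H\cdot\omega(\wedge^2H)\ \oplus\ H\cdot U\ \oplus\ Z .$$
By Witt cancellation it is enough to show that the first three summands are
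standard.

The third is a sum of $135$ copies of $(H,2q)$, and $\dim H$ is even, so it is
standard. The second is $\wedge^3H\oplus(\alpha\wedge\beta\wedge H)$. Since
$\kappa=1$, equation \eqref{Lomega} shows that it carries the form induced
from $\wedge^3\tH$. So it is standard.

For the first, choose an orthogonal basis $z_1,\dots,z_8$ of $H$ with
$q(z_i)=\pm1$. The monomials in three distinct $z_i$ split off orthogonally,
with squares $\pm4$. What remains is an orthogonal sum of eight blocks. The
$i$'th block has basis $q(z_k)z_iz_k^2$, $1\le k\le8$. If we list $k=i$ first,
its Gram matrix is
$$4q(z_i)\,(D+vv^t),\qquad D=\mathrm{diag}(6,2,\dots,2),\quad v=(3,1,\dots,1)^t .$$
The form $D+vv^t$ is the restriction of $D\oplus\langle1\rangle$ to the graph
of $v^t$. The orthogonal complement of this graph is
$\langle1+v^tD^{-1}v\rangle=\langle6\rangle$. So
$D+vv^t\iso\langle2\rangle^7\oplus\langle1\rangle$. The eight blocks contain
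$56$ entries $\pm2$ in all, and their sum is standard.
\end{proof}

\begin{proof}[Proof of theorem \ref{main10}]
Take $\kappa=-2$, by proposition \ref{kappa10}. By proposition \ref{gen10},
$w(x)w(y)$ is orthogonal to $V_{(2,2)}$. So it lies in $V_{(5)}$, and it is
determined by its products with the classes $z^4$.

Put $m=(x,z)(y,z)$ and $k=(x,y)q(z)$. Inserting $\bq$ into a product of $r$
classes multiplies the sum over matchings by $24+r$. Hence
\begin{align*}
\int x^2y^2\,\bq\,z^4&=32\,(24m^2+48mk+6k^2),\\
(x,y)\int xy\,\bq^2z^4&=32\cdot30\,(12mk+3k^2),\\
(x,y)^2\int\bq^3z^4&=32\cdot30\cdot28\cdot3k^2 .
\end{align*}
The combination of these given in the theorem is $-2(k-2m)^2$, which equals
$\int z^4w(x)w(y)$. This proves the third relation.

That relation reduces any polynomial in the generators to an element of
$$\Sym H\ \oplus\ (\Sym H\otimes\Sym^2_0H).$$
These two summands are the generalized Verma modules which cover $V_{(5)}$ and
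$V_{(2,2)}$. Only one simple root of $\g$ is not a root of $\so(H)$. So, by
the first step of the generalized Bernstein--Gelfand--Gelfand resolution
\cite{Le}, the kernel of the map onto $V_\lambda$ is generated over $\Sym H$
by the $\so(H)$-module spanned by one vector $x^{\lambda_1-\lambda_2+1}v$.
Here $x$ is a lowest weight vector of $H$, and $v$ one of $V_\lambda$. For our
two modules this vector is $x^6$, respectively $x\,w(x)$. Rational isotropic
vectors are Zariski dense among the complex ones, so the first two relations
generate these kernels.
\end{proof}

\subsection{Consequences}

\begin{corollary}
On a manifold of type OG6 we have $u_p^2=\bq^2/240$. If $p$ and $p'$ are
distinct and not collinear, then $u_pu_{p'}=0$. If $\{p,p',p''\}$ is a line,
then
$$q(z)\,u_pu_{p'}=z^2u_{p''}\qquad\text{for all }z\in H .$$
\end{corollary}
\begin{proof}
Pair both sides with $H^4(X)$, using theorem \ref{main6} and
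$\int\bq^2z^2=480\,q(z)$.
\end{proof}

\begin{corollary}\label{aut}
i) For OG6, every graded automorphism of $H^*(X)$ permutes the subspaces
$\Q u_p$, and acts on them through $\Sp_6(\F_2)$. The automorphisms which are
trivial on $H$ form the group
$$\Z/2\times\big((\Z/2)^{15}\rtimes\Sp_6(\F_2)\big)\times\mathrm O_{240}(\Q).$$

ii) For OG10, the only non-trivial graded automorphism which is trivial on $H$
is $w\mapsto-w$.
\end{corollary}
\begin{proof}
A graded automorphism normalizes $\g$, and multiplies $\int$ and $q$ by
scalars. In case (i) it therefore preserves $U$, and preserves $b_U$ and the
cubic form up to scalars. So proposition \ref{rigid} applies.

An automorphism which is trivial on $H$ commutes with $\g$ and preserves
$\int$. It acts by a sign on $\wedge^3\tH$ or on $V_{(2,2)}$, and it preserves
the forms on $U$ and $Z$. Conversely, any such transformation of the
generators preserves all the intersection numbers, and so extends to the ring.
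\end{proof}

Compare \cite{BGGG}, where the action of $\g$ is used to study automorphisms
of finite order of the tenfold.

\begin{remark}
For OG6, corollary \ref{aut} gives a homomorphism from the mapping class group
of $X$ to $\Sp_6(\F_2)$. There is a second one, since the reduction of the
lattice $H^2(X,\Z)$ modulo $2$, divided by its radical, is a six-dimensional
symplectic space. We expect the two to agree on the monodromy group, up to
conjugation, but we have not proved this.
\end{remark}

Compact K\"ahler manifolds are formal. So theorems \ref{main6} and
\ref{main10} also determine the rational homotopy types of O'Grady's
manifolds. The integral rings are not treated here.

\end{document}
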